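\documentclass{article}
\usepackage[letterpaper, margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\QCSP}{\mathrm{QCSP}}
\newcommand{\PP}{\textsf{P}}
\newcommand{\NP}{\textsf{NP}}
\newcommand{\coNP}{\textsf{coNP}}
\newcommand{\PSPACE}{\textsf{PSPACE}}
\newcommand{\mi}{\mathrm{mi}}
\newcommand{\mx}{\mathrm{mx}}
\newcommand{\pp}{\mathrm{pp}}
\newcommand{\lele}{\mathrm{ll}}
\newcommand{\lex}{\mathrm{lex}}
\newcommand{\cl}{\mathrm{cl}}
\DeclareMathOperator{\argmin}{argmin}

\begin{document}

\title{Algorithms and Complexity of\\ Quantified Temporal and Difference Constraints}
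\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\emph{Difference Logic} (DL) is built from atoms $x-y\le c$ with integer coefficients $c$.
We study DL sentences over $\Q$ in which both quantifiers occur.
When all coefficients are zero, restricting the allowed constraints gives the \emph{quantified temporal constraint satisfaction problems}, whose complexity has been known only for special classes of constraint languages.
We locate the boundary of tractability for all of them: every such problem is in \PP, or is \NP-hard or \coNP-hard.
The proof uses two new algorithms.
The first shows that every language preserved by the operation $\mi$ is tractable, and the second gives tractable languages outside the previously known classes.
Finally, we allow coefficients of absolute value up to $k$.
Sentences with $n$ quantifiers can be decided in $2^{O(n^2+n\log(k+1))}$ time, and already for $k=1$ they can encode 3-\textsc{Satisfiability} on $\Omega(n^2)$ variables.
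\end{abstract}

\bigskip
\noindent
{\bf Keywords:} Difference Logic, Quantified Constraints, Temporal Reasoning, Complexity Dichotomy.

\tableofcontents

\section{Introduction}

This introduction has four parts.
Section~\ref{sec:background} presents quantified DL and the classification problem that we solve.
Section~\ref{sec:intro-frontier} states the classification, and Section~\ref{sec:intro-time} states our result for non-zero coefficients.
Section~\ref{sec:outline} outlines the article.

\subsection{Background}\label{sec:background}

Difference Logic is a standard formalism in temporal reasoning and verification.
Its formulas are built from atoms $x-y\le c$, where $c$ is an integer and, in this article, the variables range over $\Q$.
Dabrowski, Jonsson, Ordyniak and Osipov~\cite{DJOO} analysed the existential fragment under restrictions on the arity of the clauses and on the \emph{coefficient bound} $k$, the largest absolute value of a coefficient.
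They end by asking for algorithms that handle universal quantifiers, and they observe that their method of searching through small solutions fails there.
Universal quantifiers are needed whenever the timing of some events is outside our control.

The unrestricted problem is \PSPACE-complete, so the first question is which fragments are tractable.
This has been open already for $k=0$.
A relation definable with $k=0$, that is, from the order alone, is called \emph{temporal}.
A \emph{language} $\Gamma$ is a finite set of temporal relations.
We study the following problem.

\begin{center}
\fbox{\parbox{0.92\textwidth}{$\QCSP(\Gamma)$\\[3pt]
\begin{tabular}{lp{0.74\textwidth}}
Input: & A sentence $Q_1x_1\dots Q_nx_n.\,\phi$, where $Q_i\in\{\exists,\forall\}$ and the \emph{matrix} $\phi$ is a conjunction of constraints with relations from $\Gamma\cup\{=\}$.\\
Question: & Is the sentence true over $\Q$?
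\end{tabular}}}
\end{center}

The restriction to existential quantifiers is $\CSP(\Gamma)$.
Bodirsky and K\'ara~\cite{BK} proved that $\CSP(\Gamma)$ is in \PP\ if $\Gamma$ is preserved by a constant operation, by one of four operations called $\min$, $\mi$, $\mx$ and $\lele$, or by one of their duals.
In all other cases it is \NP-complete.
Universal quantifiers change this boundary.
For instance, the relation $x=y\Rightarrow y=z$ is preserved both by $\lele$ and by constant operations, but its QCSP is \PSPACE-complete~\cite{ZMW}.

\subsection{Tractable Fragments}\label{sec:intro-frontier}

Our main result determines the tractable languages.
The \emph{dual} of a language is obtained by reversing the order of $\Q$.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a finite set of temporal relations.
Then $\QCSP(\Gamma)$ is in \PP\ if $\Gamma$ or its dual is
\begin{enumerate}
\item of type $\cup$, $\cap$ or $\triangle$ (this includes all languages preserved by $\min$, $\mi$ or $\mx$),
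\item guarded Ord-Horn in the sense of Chen and Wrona~\cite{CW12}, or
\item head-guarded.
\end{enumerate}
Otherwise, $\QCSP(\Gamma)$ is \NP-hard or \coNP-hard.
\end{theorem}

The three types are defined in Section~\ref{sec:levels}, and head-guarded languages in Section~\ref{sec:guarded}.
Table~\ref{tb:summary} shows which cases are new.

\begin{table}[t]\centering
\begin{tabular}{|l|l|l|}\hline
Language (up to duality) & $\QCSP(\Gamma)$ & Source\\\hline
preserved by $\min$ or $\mx$ & in \PP & \cite{BCW}\\\hline
preserved by $\mi$ & in \PP & Theorem~\ref{thm:min}\\\hline
Ord-Horn & in \PP\ or \coNP-hard & \cite{RSW}\\\hline
preserved by $\lele$, not Ord-Horn & in \PP\ or \coNP-hard & Theorems~\ref{thm:min}, \ref{thm:guarded}, \ref{thm:ll}\\\hline
other, with constant endomorphism & \NP-hard or \coNP-hard & Theorem~\ref{thm:rest}\\\hline
other, without constant endomorphism & \NP-hard & \cite{BK}\\\hline
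\end{tabular}
\caption{Complexity landscape for quantified temporal constraints.}\label{tb:summary}
\end{table}

Our first algorithm treats all languages in item~1 in the same way.
It reduces the game played on $\Q$ to polynomially many Boolean games.
Each of these concerns a single point of the line and records which variables land on that point.
A fixed-point computation finds the variables that can escape below the point, and these are deleted from the Boolean game.
For $\mi$, the resulting games are quantified Horn formulas.

Our second algorithm applies when the existential player never has to repeat a value.
It handles, for example, the language with the three relations
\begin{equation}\label{eq:example}
z>x\vee z>y,\qquad x\le y,\qquad x\ne y\vee u\ne v,
\end{equation}
which belongs neither to item~1 nor to item~2.
The lower bounds show that these algorithms, together with the one for guarded Ord-Horn languages, cover every tractable language, unless $\PP=\NP$.

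We end this part with earlier work.
Bodirsky and Chen~\cite{BC} classified the languages definable from equality, and Zhuk, Martin and Wrona~\cite{ZMW} determined the exact complexity of the hard cases.
Charatonik and Wrona~\cite{CWa,CWb} classified the positive languages, and Wrona~\cite{Wrona} the dually-closed ones.
Bodirsky, Chen and Wrona~\cite{BCW} proved tractability for $\min$ and $\mx$.
The closest work is the dichotomy for Ord-Horn languages by Rydval, Semani\v{s}inov\'a and Wrona~\cite{RSW}.
Its central step is an algorithm for the relation
\[M^+(x,y,z)\;\equiv\; (x=y\Rightarrow x\ge z),\]
whose complexity had been open for more than ten years.
This relation is of type $\cap$, so Theorem~\ref{thm:min} gives a short new proof of that step.

We use the classifications of equality, positive and Ord-Horn languages as black boxes.
We also borrow some ideas.
Describing a temporal relation by the sets of coordinates at which its tuples are minimal goes back to~\cite{BK}.
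Combining strategies by a surjective operation is standard~\cite{BBCJK}.
The gadget in Lemma~\ref{lem:mplus} that uses two points of the line follows the \coNP-hardness proof in~\cite{RSW} in spirit.

\subsection{Time Complexity}\label{sec:intro-time}

Existential DL sentences with $n$ variables and fixed $k$ can be decided in $2^{O(n\log n)}$ time~\cite{DJOO}.
With both quantifiers, the exponent becomes quadratic.

\begin{theorem}\label{thm:time}
A prenex DL sentence with $n$ quantifiers and coefficient bound $k$ can be decided in $2^{O(n^2+n\log(k+1))}$ time, up to a factor polynomial in its length.
Conversely, 3-\textsc{Satisfiability} on $N$ variables reduces in polynomial time to such sentences with $n=O(\sqrt N)$ and $k=1$.
\end{theorem}

Thus, a $2^{O(n^{2-\varepsilon})}$ time algorithm for $k=1$ would solve 3-\textsc{Satisfiability} in $2^{O(N^{1-\varepsilon/2})}$ time.
The upper bound is the classical argument by quantifier elimination, and the reduction uses the classical doubling of distances by alternating quantifiers; see~\cite{FR} for both techniques.

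\subsection{Outline}\label{sec:outline}

Section~\ref{sec:prelims} contains the preliminaries.
The algorithms are in Section~\ref{sec:upper}.
The hardness results and the proof of Theorem~\ref{thm:main} are in Section~\ref{sec:lower}.
Section~\ref{sec:general} proves Theorem~\ref{thm:time}, and Section~\ref{sec:conclusion} lists some remaining questions.

\section{Preliminaries}\label{sec:prelims}

We fix notation in Section~\ref{sec:qc} and state the results that we cite in Section~\ref{sec:known}.
Section~\ref{sec:levels} contains two lemmas about temporal relations that are used throughout.

\subsection{Quantified Constraints}\label{sec:qc}

We view a sentence as a game in which the players $\exists$ and $\forall$ choose values in the order of the prefix.
The player $\exists$ wins if the matrix holds at the end.
A \emph{position} is a sequence of values for an initial segment of the prefix.
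It is \emph{winning} if $\exists$ has a winning strategy from it.

We write $[\Gamma]$ for the set of relations definable from $\Gamma$ and equality using $\wedge$, $\exists$ and $\forall$.
Adding finitely many relations from $[\Gamma]$ to $\Gamma$ does not change the complexity of $\QCSP(\Gamma)$, since we can substitute their definitions.
A definition without $\forall$ is \emph{primitive positive}.

We name the coordinates of a relation by variables.
To \emph{contract} a relation along a partition of its coordinates is to identify the variables within each block.
A tuple is \emph{injective} if its entries are distinct.
Membership in a temporal relation depends only on the order type of a tuple.
We may therefore move the entries of a tuple freely as long as we keep their order.

A binary operation \emph{preserves} a relation if applying it coordinatewise to two tuples of the relation gives a tuple of the relation.
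A surjective operation that preserves $\Gamma$ also preserves $[\Gamma]$.
An \emph{endomorphism} of $\Gamma$ is a unary operation that preserves $\Gamma$.

\subsection{Temporal Languages}\label{sec:known}

For our purposes, a binary operation on $\Q$ is determined by the way it orders the pairs $(x,y)$.
We use the following operations from~\cite{BK}; see also~\cite{BGR}.
\begin{itemize}
\item The operations $\min$, $\mi$ and $\mx$ first order the pairs by $\min(x,y)$.
Among pairs with the same minimum, $\mi$ has three classes, in the order $x=y$, then $x>y$, then $x<y$.
The operation $\mx$ has two classes, first $x\ne y$ and then $x=y$.
\item The operation $\pp$ puts the pairs with $x\le0$ below those with $x>0$.
It orders the former by $x$ and the latter by $y$.
\item The operation $\lele$ is like $\pp$, but it breaks ties using the other argument.
\item The operation $\lex$ orders the pairs by $x$ and breaks ties by $y$.
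\end{itemize}
A language preserved by $\min$, $\mi$ or $\mx$ is preserved by $\pp$, and a language preserved by $\lele$ is preserved by $\lex$.
We choose $\lele$ and $\lex$ to be bijections $\Q^2\to\Q$, which is possible because the corresponding orders are dense and have no endpoints.

Two strategies $\sigma$ and $\tau$ for the same prefix give a strategy $\lex(\sigma,\tau)$.
It decodes each move of $\forall$ as a pair, answers the two components using $\sigma$ and $\tau$, and encodes the two answers.
Its final position is $\lex(p,q)$, where $p$ is a final position for $\sigma$ and $q$ is one for $\tau$.

\begin{theorem}[\cite{BK}]\label{thm:BK}
Let $\Gamma$ be a language.
\begin{enumerate}
\item $\CSP(\Gamma)$ is in \PP\ if $\Gamma$ has a constant endomorphism, or if $\Gamma$ or its dual is preserved by $\min$, $\mi$, $\mx$ or $\lele$. Otherwise it is \NP-hard.
\item Suppose that $\Gamma$ has no constant endomorphism.
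Then each endomorphism agrees with an automorphism on every finite set.
Moreover, $<$ has a primitive positive definition in $\Gamma$, or $\Gamma$ is preserved by all permutations of $\Q$, or $\CSP(\Gamma)$ is \NP-hard.
\end{enumerate}
\end{theorem}

An \emph{equality relation} is one that is preserved by all permutations of $\Q$.
It is \emph{negative} if it is a conjunction of equalities and of disjunctions of disequalities.
Note that a negative relation containing the constant tuples is a conjunction of equalities.
A relation is \emph{positive} if it is definable from $\le$ using $\wedge$ and $\vee$, or equivalently if it is preserved by all weakly increasing maps.
It is \emph{Ord-Horn} if it is a conjunction of clauses $x_1\ne y_1\vee\dots\vee x_m\ne y_m\vee u\ge v$, where the last literal may be absent.
Ord-Horn relations include the negative ones and are preserved by $\lele$ and its dual.
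Guarded Ord-Horn languages form a syntactic subclass~\cite{CW12}, which we need only through the next theorem.

\begin{theorem}\label{thm:known}
Let $\Gamma$ be a language.
\begin{enumerate}
\item If $\Gamma$ consists of equality relations that are not all negative, then $\QCSP(\Gamma)$ is \NP-hard or \coNP-hard~\cite{BC}.
\item If $\Gamma$ is positive and is preserved neither by $\min$ nor by $\max$, then $\QCSP(\Gamma)$ is \NP-hard~\cite{CWa,CWb}.
\item If $\Gamma$ is guarded Ord-Horn, then $\QCSP(\Gamma)$ is in \PP~\cite{CW12}.
If $\Gamma$ is Ord-Horn, is not guarded Ord-Horn, and is preserved neither by $\pp$ nor by its dual, then $\QCSP(\Gamma)$ is \coNP-hard~\cite{RSW}.
\end{enumerate}
\end{theorem}

\subsection{Levels}\label{sec:levels}

A \emph{level} of a tuple $p$ is a maximal set of coordinates with the same value.
For a non-empty set $U$ of coordinates, $\argmin_U(p)$ is the set of coordinates in $U$ at which $p$ is smallest.
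For a relation $R$, let
\[\M_U(R)=\{\argmin_U(q):q\in R\}.\]
Let $T$ be a level of $p$, and let $U$ consist of $T$ and all coordinates above it.
We say that $T$ \emph{passes} in $R$ if $T\in\M_U(R)$, and that it \emph{fails} otherwise.
A tuple $q$ \emph{refines} $p$ if $p_x<p_y$ implies $q_x<q_y$.

\begin{lemma}\label{lem:shuffle}
Suppose that all levels of $p$ pass in $R$.
If $R$ is preserved by $\lele$, then $R$ contains a refinement of $p$; in particular, $p\in R$ if $p$ is injective.
If $R$ is preserved by $\pp$, then $p\in R$.
\end{lemma}
\begin{proof}
Let $f$ be the operation, let $T_1<\dots<T_m$ be the levels, and let $U_j=T_j\cup\dots\cup T_m$.
Choose $q^j\in R$ that is zero on $T_j$ and positive on $U_{j+1}$.
Put $s^m=q^m$ and $s^j=f(q^j,s^{j+1})$.
The tuple $s^j$ places $T_j$ below $U_{j+1}$, and it keeps the strict inequalities of $s^{j+1}$ on $U_{j+1}$.
Hence $s^1$ refines $p$.
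If $f=\pp$, then $s^j$ is also constant on $T_j$ and keeps the ties of $s^{j+1}$ on $U_{j+1}$, so $s^1$ has the order type of $p$.
\end{proof}

A \emph{min-constraint} $(U,\M)$ requires that $\argmin_U\in\M$, where $\M$ is a family of non-empty subsets of $U$.
It has \emph{type} $\cup$, $\cap$ or $\triangle$ if $\M\cup\{\varnothing\}$ is closed under union, intersection or symmetric difference, respectively.
A language has one of these types if each of its relations is a conjunction of min-constraints of that type.
Equality has all three types.

By Lemma~\ref{lem:shuffle}, a relation $R$ preserved by $\pp$ is the conjunction of the min-constraints $(U,\M_U(R))$.
Applying $\min$, $\mi$ or $\mx$ to two tuples with the same minimum on $U$ shows that languages preserved by these operations have type $\cup$, $\cap$ or $\triangle$, respectively.
Similarly, if $R$ is preserved by $\lex$, then each $(U,\M_U(R))$ has type $\cap$.

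A clause $z\ge\min Y$ with $z\notin Y$ is \emph{prime} for a non-empty relation $R$ if it holds in $R$ and no proper subset of $Y$ has this property.
If a singleton level $\{z\}$ of $p$ fails in $R$, then $R$ has a prime clause $z\ge\min Y$ in which $Y$ lies above $z$ in $p$.

\begin{lemma}\label{lem:prime}
Let $R$ be preserved by $\lele$, let $z\ge\min Y$ be prime for $R$, and let $P$ be the projection of $R$ to $\{z\}\cup Y$.
\begin{enumerate}
\item Every tuple in $P$ is constant or satisfies $z>\min Y$.
\item Suppose that $P$ is not the binary relation $=$.
Then $P$ contains every injective tuple whose smallest coordinate is not $z$.
Moreover, $[\{R\}]$ contains $\le$ if $P$ contains the constant tuples, and it contains $<$ otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $q\in P$ has $z=\min Y$, and that this minimum is attained on a proper subset $Y_0$ of $Y$.
By primality, some $q'\in P$ has $z<\min Y_0$.
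Then $\lex(q,q')$ has $z<\min Y$, a contradiction.
This proves item~1.

For each $y\in Y$, primality gives a tuple in which $z$ is below all of $Y\setminus\{y\}$.
We can take it to have $y<z$, by item~1 if $|Y|\ge2$ and by assumption if $|Y|=1$.
These tuples show that all levels of an injective tuple pass, provided that $z$ is not its smallest coordinate.
So Lemma~\ref{lem:shuffle} applies.

Finally, take variables $v_0,\dots,v_{|Y|}$.
For each $i\ge1$, impose $P$ on them with $v_i$ in the role of $z$.
Every injective tuple in which $v_0$ is smallest is a solution.
By item~1, every solution is constant or has $v_0$ as its unique minimum.
The projection to $(v_0,v_1)$ is therefore $\le$ or $<$, as claimed.
\end{proof}

\section{Upper Bounds}\label{sec:upper}

This section contains the two algorithms.
Section~\ref{sec:minalg} handles min-constraints.
Section~\ref{sec:guarded} handles head-guarded languages by a reduction to min-constraints.

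\subsection{Quantified Min-Constraints}\label{sec:minalg}

\begin{theorem}\label{thm:min}
If $\Gamma$ has type $\cup$, $\cap$ or $\triangle$, then $\QCSP(\Gamma)$ is in \PP.
\end{theorem}

Let $\Phi$ be a sentence whose matrix is a conjunction of min-constraints of one type.
Identifying variables within a min-constraint does not change its type, so we regard each $U$ as a set of variables.
We name the variables $1,\dots,n$ in the order of the prefix.

Let $T\subseteq\{1,\dots,i\}$, and let $C$ be a set of variables disjoint from $T$.
We define a Boolean sentence $B_i(T,C)$ with a variable $b_j$ for each $j\notin C$.
\begin{itemize}
\item For $j\le i$, the value of $b_j$ is fixed to $1$ if $j\in T$ and to $0$ otherwise.
\item For $j>i$, the variable $b_j$ is quantified as $j$ is in $\Phi$.
\item Each constraint $(U,\M)$ with $U\cap C=\varnothing$ contributes the condition
$\{j\in U:b_j=1\}\in\M\cup\{\varnothing\}$.
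\end{itemize}
One should think of a fixed point of $\Q$.
The variables in $C$ lie below it, those with $b_j=1$ lie on it, and those with $b_j=0$ lie above it.
We abbreviate $B_j(\{j\},C)$ to $B(j,C)$.

Depending on the type, these sentences are quantified dual Horn, Horn or affine formulas.
They can therefore be decided in polynomial time~\cite{CKS}.
They are also \emph{monotone} in $C$: a true sentence stays true when $C$ grows.
Indeed, $\exists$ can keep her strategy, pretend that the deleted universal variables are $0$, and ignore the deleted existential ones.

A set $C$ is \emph{$i$-closed} if it contains no universal variable $j>i$, and $B(j,C)$ is false for every existential variable $j>i$ outside $C$.
For $L\subseteq\{1,\dots,i\}$, compute a set $\cl_i(L)$ as follows.
Start with $C=L$, and as long as there is an existential $j>i$ outside $C$ such that $B(j,C)$ is true, add it to $C$.
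This takes polynomial time.
By monotonicity, $\cl_i(L)$ is the least $i$-closed set containing $L$, so it grows with $L$.
Theorem~\ref{thm:min} now follows from the next lemma.

\begin{lemma}\label{lem:criterion}
The sentence $\Phi$ is true if and only if
\begin{enumerate}[(a)]
\item $B(j,\cl_j(\varnothing))$ is true for every universal variable $j$, and
\item $j\in\cl_{j-1}(\{1,\dots,j-1\})$ for every existential variable $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
{\bf Forward direction.}
We consider two statements about a winning position $(a_1,\dots,a_i)$ and an $i$-closed set $C$.
\begin{enumerate}[leftmargin=3em]
\item[$(\mathrm A_i)$] Suppose that $C$ contains every $l\le i$ with $a_l<\theta$.
If $\exists$ continues with a winning strategy and $\forall$ plays only values that are at least $\theta$, then every variable outside $C$ gets a value that is at least $\theta$.
\item[$(\mathrm B_i)$] If $i\notin C$ and $a_l>a_i$ for all $l<i$ outside $C$, then $B(i,C)$ is true.
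\end{enumerate}
First, $(\mathrm A_i)$ implies $(\mathrm B_i)$.
To win the Boolean game, $\exists$ simulates the game on $\Q$.
She translates the universal moves $1$ and $0$ into $a_i$ and $a_i+1$, and she sets an existential $b_j$ to $1$ exactly when her winning strategy chooses $a_i$.
By $(\mathrm A_i)$ with $\theta=a_i$, no variable outside $C$ is smaller than $a_i$.
So if $U\cap C=\varnothing$, then $\{j\in U:b_j=1\}$ is empty or equals $\argmin_U$, and all Boolean conditions hold.

We prove $(\mathrm A_i)$ by downward induction on $i$.
Suppose that it fails, and let $j$ be the first variable outside $C$ with a value below $\theta$.
Then $j>i$ and $j$ is existential.
The position after $j$ is winning, the set $C$ is $j$-closed, and all earlier variables outside $C$ are larger than $a_j$.
So $B(j,C)$ is true by $(\mathrm B_j)$.
This contradicts the assumption that $C$ is $i$-closed.

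Now assume that $\Phi$ is true.
For (a), let $\forall$ place $j$ below all earlier values and apply $(\mathrm B_j)$ with $C=\cl_j(\varnothing)$.
For (b), take any play of a winning strategy up to and including $j$.
Apply $(\mathrm A_{j-1})$ with $C=\cl_{j-1}(\{1,\dots,j-1\})$ and with $\theta$ larger than $a_1,\dots,a_j$.
Since $a_j<\theta$, we get $j\in C$.

\medskip\noindent
{\bf Backward direction.}
Assume (a) and (b).
After $i$ moves, let $T_1<\dots<T_m$ be the levels of the position.
Put $L_s=T_1\cup\dots\cup T_{s-1}$ for $1\le s\le m+1$.
We show that $\exists$ can maintain the following invariant:
\[B_i(T_s,\cl_i(L_s))\text{ is true for all } s\le m.\]
For $i=n$ this says that every constraint holds, since we can take $T_s$ to be the lowest level that meets its set $U$.

Let $j=i+1$.
Whoever places $j$, a level $T_s$ strictly below $j$ must continue its Boolean game with $b_j=0$, and a level that $j$ joins must continue with $b_j=1$.
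For a level strictly above $j$, the set of deleted variables becomes $\cl_j(L_s\cup\{j\})$.
This set contains $j$ and $\cl_i(L_s)$, so the invariant for such a level survives by monotonicity.

Suppose that $j$ is universal.
Then $\cl_j(L_s)=\cl_i(L_s)$, and both values of $b_j$ keep every Boolean sentence true.
If $j$ forms a new level directly above $L_s$, then $B(j,\cl_j(L_s))$ is true by (a) and monotonicity.

Suppose that $j$ is existential.
By (b), there is a least $t\le m+1$ with $j\in\cl_i(L_t)$.
For $s<t$ we have $\cl_j(L_s)=\cl_i(L_s)$, and $b_j$ is the next variable in the Boolean game of $T_s$.
If $b_j=0$ loses one of these games, then $\exists$ adds $j$ to the lowest such level.
There $b_j=1$ wins, and at all lower levels $b_j=0$ wins.
Otherwise, $\exists$ makes $j$ a new level directly above $L_t$.
It remains to check that $B(j,C)$ is true for $C=\cl_j(L_t)$.
If it were false, then $C$ would be $i$-closed and would contain $\cl_i(L_t)$.
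This is impossible because $j\notin C$.
\end{proof}

\subsection{Head-Guarded Languages}\label{sec:guarded}

Let $R$ be preserved by $\lele$, let $a$ and $b$ be two coordinates, and let $R^=$ be the contraction of $R$ that identifies $b$ with $a$.
A \emph{slit} of $R$ at $(a,b)$ is a tuple $p\notin R$ such that
\begin{itemize}
\item $\{a,b\}$ is the only level of $p$ with more than one element,
\item the two tuples $p^+$ and $p^-$, obtained by moving $b$ slightly up or down, belong to $R$, and
\item $R^=$ is non-empty.
\end{itemize}
We may view $p$ as an injective tuple outside $R^=$.
By Lemma~\ref{lem:shuffle}, one of its levels fails in $R^=$.
The coordinate that forms the lowest failing level is the \emph{head} of the slit.
The slit is \emph{strict} if its head is $a$ and $R$ satisfies the clause $a\ne b\vee a>\min Y$, where $Y$ is the set of coordinates above $a$ in $p$.
(We take $\min\varnothing=+\infty$.)

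A language $\Gamma$ is \emph{head-guarded} if it is preserved by $\lele$ and every slit of every relation in $[\Gamma]$ is strict.

\begin{theorem}\label{thm:guarded}
If $\Gamma$ is head-guarded, then $\QCSP(\Gamma)$ is in \PP.
\end{theorem}

We use two kinds of clauses.
An \emph{open clause} has the form
\[z\ne x_1\vee\dots\vee z\ne x_m\vee z>\min Y.\]
It says that the argmin of its variables does not contain all of $z,x_1,\dots,x_m$, so it is a min-constraint of type $\cap$.
A \emph{weak clause} $(z,Y)$, where $z\notin Y$, says that $z>\min Y$ or that all variables in $Y$ are equal to $z$.
Its \emph{strict version} is $z>\min Y$.

\begin{lemma}\label{lem:strict}
Let $\Psi$ be a true sentence whose matrix is a conjunction of weak clauses.
If the conjunction of their strict versions is satisfiable, then $\Psi$ remains true when all clauses are made strict.
\end{lemma}
\begin{proof}
We use induction on the number of quantifiers.
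Let $r$ satisfy the strict versions.
Its existence shows that no set $Y$ is empty.
We eliminate the last variable $x$ to obtain a sentence $\Psi'$ that meets the hypotheses and whose strict version implies that of $\Psi$.

Suppose that $x$ is universal.
No clause has the form $(x,Y)$, since $\forall$ would win by choosing $x$ small.
Obtain $\Psi'$ by deleting $x$ from all sets $Y$.
Any winning position $q$ just before $x$ satisfies the shortened clauses strictly, because $\forall$ may choose $x$ large.
Hence $\Psi'$ is true.
Moreover, $\lex(q,r)$, with $x$ omitted from $r$, satisfies all its clauses strictly.
The strict version of $\Psi'$ clearly implies that of $\Psi$.

Suppose that $x$ is existential.
Delete all clauses containing $x$.
For each pair of deleted clauses $(z,Y)$ and $(x,Y')$ with $x\in Y$, add the clause $(z,(Y\cup Y')\setminus\{x,z\})$.
The new clause follows from the two old ones, both in the weak and in the strict version.
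So $\Psi'$ meets the hypotheses.
Now take values that satisfy the clauses of $\Psi'$ strictly.
Let $\mu$ be the maximum of $\min Y'$ over the clauses $(x,Y')$, or $-\infty$ if there are none.
Each clause $(z,Y)$ with $x\in Y$ has $z>\min(Y\setminus\{x\})$ or $z>\mu$.
A sufficiently small $x>\mu$ therefore satisfies all deleted clauses strictly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:guarded}]
Let $\Phi$ be an instance.
We regard each constraint as a relation on its set of distinct variables.
Call a partition of this set \emph{playable} if, in each block, all variables except possibly the first in the prefix are universal.
Every refinement of a playable partition is playable.
The algorithm has three steps.
\begin{enumerate}
\item Reject if the matrix is unsatisfiable.
As long as the matrix implies $x_i=x_j$ for some $i<j$, reject if $x_j$ is universal, and otherwise replace $x_j$ by $x_i$.
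\item Reject if the contraction of some constraint along a playable partition is empty.
\item Form a sentence $\Phi^\circ$ with the same prefix.
For each constraint $R$, its matrix contains all open clauses that hold in $R$, and the clause $z>\min Y$ for every prime clause $z\ge\min Y$ of $R$.
Accept if and only if $\Phi^\circ$ is true.
\end{enumerate}
Step~1 takes polynomial time, because $\CSP(\Gamma\cup\{<\})$ is in \PP\ by Theorem~\ref{thm:BK}.
Step~3 takes polynomial time by Theorem~\ref{thm:min}.
Steps~1 and~2 reject only false sentences; in Step~2, the player $\forall$ wins by making each block constant.
After Step~1 the matrix has an injective solution, obtained by applying $\lex$ to solutions that separate the individual pairs.
It remains to show that $\Phi$ and $\Phi^\circ$ are equivalent when Step~3 is reached.

\medskip\noindent
{\bf Forward direction.}
Let $\sigma$ win $\Phi$.
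By Lemma~\ref{lem:prime}, the matrix of $\Phi$ implies the weak clause $(z,Y)$ for each prime clause $z\ge\min Y$.
The injective solution satisfies all these clauses strictly.
By Lemma~\ref{lem:strict}, some strategy $\tau$ always satisfies them strictly.
Then $\lex(\sigma,\tau)$ wins $\Phi^\circ$.
It satisfies every open clause that $\sigma$ satisfies, and whenever $\sigma$ makes the variables of a weak clause equal, their order is decided by $\tau$.

\medskip\noindent
{\bf Backward direction.}
Let $\sigma$ win $\Phi^\circ$, and let $\tau$ always choose a value that has not been used before.
Then $\lex(\sigma,\tau)$ wins $\Phi^\circ$ and never repeats an earlier value.
In its final positions, the levels within each constraint form a playable partition.
So it suffices to prove the following claim for each constraint $R$.
\begin{quote}
If $p$ satisfies the clauses that $R$ contributes to $\Phi^\circ$, and the levels of $p$ form a playable partition, then $p\in R$.
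\end{quote}
Take a counterexample $p$ with as many levels as possible.
If $p$ is injective, then some level fails in $R$ by Lemma~\ref{lem:shuffle}.
This gives a prime clause whose strict version is violated by $p$, a contradiction.

Otherwise, let $T$ be any level with at least two elements, and split it into two non-empty parts.
Let $R'$ be the contraction of $R$ along the resulting partition, and let $a$ and $b$ be the coordinates for the two parts.
Moving $b$ slightly up or down keeps all open clauses satisfied.
By the choice of $p$, both resulting tuples lie in $R'$.
The relation $(R')^=$ is the contraction of $R$ along the levels of $p$, and it is non-empty by Step~2.
Thus $p$ is a slit of $R'$, and this slit is strict.

In particular, $T$ is the lowest level of $p$ that fails in $(R')^=$.
This relation does not depend on $T$, so $T$ is the only level with more than one element.
Strictness now says that $R$ satisfies the open clause
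\[\bigvee_{x\in T\setminus\{z\}}z\ne x\;\vee\; z>\min Y,\]
where $z\in T$ and $Y$ is the set of coordinates above $T$.
But $p$ violates this clause, a contradiction.
\end{proof}

The claim in the proof is immediate for a constraint that is a conjunction of open clauses, weak clauses and disjunctions of disequalities.
Hence the algorithm is correct for every language consisting of such relations, including~\eqref{eq:example}.
That language is not Ord-Horn because of its first relation.
Its third relation is not a conjunction of min-constraints, since all levels of the tuple $x=y<u=v$ pass, and the same holds for the dual.

\section{Lower Bounds}\label{sec:lower}

We treat the languages preserved by $\lele$ in Section~\ref{sec:ll} and the remaining languages in Section~\ref{sec:rest}.
Section~\ref{sec:proof} puts the pieces together.

\subsection{Languages Preserved by ll}\label{sec:ll}

Throughout this section, $\Gamma$ is preserved by $\lele$ and is not Ord-Horn.
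Every relation in $[\Gamma]$ is then preserved by $\lele$ and $\lex$.
We prove the following result.

\begin{theorem}\label{thm:ll}
If $\Gamma$ is neither of type $\cap$ nor head-guarded, then $\QCSP(\Gamma)$ is \coNP-hard.
\end{theorem}

\begin{lemma}\label{lem:M}
The relations $<$ and $z>\min(x_1,\dots,x_m)$ belong to $[\Gamma]$, and the latter has a definition of size linear in $m$.
\end{lemma}
\begin{proof}
Let $R\in\Gamma$ and $p\notin R$, and contract $R$ along the levels of $p$.
If the contraction is empty, then $R$ satisfies a disjunction of disequalities that $p$ violates.
Otherwise, Lemma~\ref{lem:shuffle} shows that $p$ violates a prime clause $z\ge\min Y$ of the contraction.
If $|Y|=1$, then $R$ satisfies an Ord-Horn clause that $p$ violates.
Since $\Gamma$ is not Ord-Horn, the case $|Y|\ge2$ must occur for some $R$ and $p$.

Take the relation $P(z',y_1,\dots,y_l)$ from Lemma~\ref{lem:prime} for this clause, and let $\trianglelefteq$ be the relation $\le$ or $<$ that the lemma provides.
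Define $N(z,x,y)$ by
\[\exists z',y_1,\dots,y_l.\;P(z',y_1,\dots,y_l)\wedge z'\trianglelefteq z\wedge x\trianglelefteq y_1\wedge\bigwedge_{i\ge2}y\trianglelefteq y_i.\]
By Lemma~\ref{lem:prime}, the relation $N$ contains all tuples with $z>\min(x,y)$, and any other tuple in it is constant.
Thus $\forall y.\,N(z,x,y)$ defines $z>x$.
The displayed formula with $<$ in place of $\trianglelefteq$ defines $z>\min(x,y)$.
Chaining copies of this relation gives the case of $m$ arguments.
\end{proof}

\begin{lemma}\label{lem:head}
If some $R\in[\Gamma]$ has a slit $p$ at $(a,b)$ whose head is not $a$, then $\QCSP(\Gamma)$ is \coNP-hard.
\end{lemma}
\begin{proof}
Let $z$ be the head, and let $Y$ be the set of coordinates above $z$ in $p$.
Define $G(\alpha,u,\theta,s)$ to hold if some tuple in $R$ has $a=\alpha$, $b=u$ and $z=s$, and all its coordinates in $Y$ exceed $\theta$.
Then $G\in[\Gamma]$.
Call $\theta$ \emph{admissible} if $z$ is below $a$ in $p$ and $\theta<\min(\alpha,u)$, or if $z$ is above $a$ in $p$ and $\theta>\max(\alpha,u)$.
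For admissible $\theta$ we make two observations.
\begin{itemize}
\item If $u\ne\alpha$, then $G$ holds for some $s<\theta$.
This is witnessed by a tuple with the order type of $p^+$ or $p^-$, placed so that $\theta$ lies between $z$ and $Y$.
\item If $u=\alpha$, then $G$ holds for some $s$, and every such $s$ exceeds $\theta$.
The second part holds because the level of $z$ fails in $R^=$.
For the first part, suppose first that $z$ is below $a$; then any tuple in $R^=$ can be placed above $\theta$ with $a=\alpha$.
If $z$ is above $a$, then the level of $a$ passes.
So some tuple in $R^=$ has all of $Y$ above $a$, and we can move $Y$ above $\theta$.
\end{itemize}

Let $F$ be a propositional formula in CNF with $n$ variables.
We write $(i,v)$ for the literal saying that variable $i$ has the value $v\in\{0,1\}$.
The sentence first chooses existential variables $\alpha_{i,0}<\alpha_{i,1}$ for $1\le i\le n$, and then universal variables $u_1,\dots,u_n$.
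All remaining variables are existential.
We require that $\theta$ lies below all earlier variables if $z$ is below $a$, and above all of them otherwise.
We add the constraints
\begin{itemize}
\item $G(\alpha_{i,v},u_i,\theta,s_{i,v})$ for every literal $(i,v)$,
\item $g_c>s_{i,v}$ for every clause $c$ of $F$ and every literal $(i,v)$ in $c$, and
\item $\theta>\min_c g_c$.
\end{itemize}
If $F$ has a satisfying assignment $f$, then $\forall$ plays $u_i=\alpha_{i,f(i)}$.
This forces every $g_c$ above $\theta$, so $\exists$ loses.
If $F$ is unsatisfiable, then for any choice of the $u_i$ there is a clause $c$ such that $u_i\ne\alpha_{i,v}$ for all its literals.
The player $\exists$ places the corresponding $s_{i,v}$ and $g_c$ below $\theta$ and wins.
So the sentence is true exactly when $F$ is unsatisfiable.
\end{proof}

\begin{lemma}\label{lem:getmplus}
Suppose that no relation in $[\Gamma]$ has a slit as in Lemma~\ref{lem:head}.
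If $\Gamma$ is not head-guarded, then $M^+\in[\Gamma]$.
\end{lemma}
\begin{proof}
Let $p$ be a slit of $R\in[\Gamma]$ at $(a,b)$ that is not strict, and let $Y$ be the set of coordinates above $a$ in $p$.
The head is $a$, so $a\ge\min Y$ holds in $R^=$.
Since the slit is not strict, some $q\in R^=$ has $a=\min Y$.

We first show that $\le$ belongs to $[\Gamma]$.
Choose a prime clause $a\ge\min Y_0$ of $R^=$ with $Y_0\subseteq Y$.
The tuple $q$ has $a=\min Y_0$, so it is constant on $\{a\}\cup Y_0$ by Lemma~\ref{lem:prime}.
The same lemma gives $\le$, unless $Y_0=\{y\}$ and $a=y$ throughout $R^=$.
In this case, let $P$ be the projection of $R$ to $(a,b,y)$.
It contains the constant tuples and the order types $a<b<y$ and $b<a<y$.
Suppose that $y$ is the unique minimum of some tuple in $P$.
By Lemma~\ref{lem:shuffle}, $P$ then contains $y<a<b$ and $y<b<a$.
So $y<a=b$ is a slit of $P$ with head $y$, contrary to our assumption.
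Hence $y\ge\min(a,b)$ holds in $P$.
Since $P$ contains both constant and injective tuples, Lemma~\ref{lem:prime} gives $\le$.

Now consider the triples $(a,b,w)$ such that $R$ has a tuple with these values of $a$ and $b$ and with $w\le y$ for all $y\in Y$.
If $a\ne b$, then every $w$ is possible, by $p^+$ or $p^-$.
If $a=b$, then $w\le a$ is necessary because $a\ge\min Y$ holds in $R^=$, and it is sufficient because of $q$.
This defines $M^+$.
\end{proof}

\begin{lemma}\label{lem:mplus}
If $M^+\in[\Gamma]$ and $\Gamma$ is not of type $\cap$, then $\QCSP(\Gamma)$ is \coNP-hard.
\end{lemma}
\begin{proof}
Note that $M^+(x,x,z)$ defines $z\le x$.
For $R\in\Gamma$, all min-constraints $(U,\M_U(R))$ have type $\cap$.
So there are $R\in\Gamma$ and $p\notin R$ such that $p$ satisfies all of them.
Then all levels of $p$ pass, and $p$ satisfies every equality that holds throughout $R$.
After contracting these equalities, we may assume that $R$ contains an injective tuple.

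For a set $J$ of levels of $p$, a \emph{$J$-refinement} is a refinement of $p$ that is constant on each level in $J$.
By Lemma~\ref{lem:shuffle}, $R$ contains a $\varnothing$-refinement.
It contains no $J$-refinement when $J$ is the set of all levels.
Take an inclusion-minimal $J$ for which $R$ contains no $J$-refinement.

\medskip\noindent
{\bf Case 1: $J=\{T\}$.}
Applying $\lex$ to a refinement of $p$ and an injective tuple gives an injective refinement $p'\in R$.
Define a relation $R'$ on two new coordinates $a,b$ and the coordinates outside $T$.
It is obtained from
\[R\;\wedge\;M^+(a,b,w)\;\wedge\;\bigwedge_{x\in T}a\le x\le w\]
by quantifying $w$ and the variables in $T$ existentially.
Then $(R')^=$ is the contraction of $R$ that identifies the variables in $T$.
Let $p''$ be obtained from $p'$ by replacing $T$ with a single level $\{a,b\}$.
We have $p''\notin R'$, since otherwise $R$ would contain a $J$-refinement.
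If $b$ is moved slightly, then $p'$ provides a witness for $R'$, with $T$ placed just above $a$.
Since $T$ passes in $R$, the relation $(R')^=$ is non-empty and the level of $a$ passes in it.
So $p''$ is a slit whose head is not $a$, and Lemma~\ref{lem:head} applies.

\medskip\noindent
{\bf Case 2: $|J|\ge2$.}
Choose levels $T_0<T_1$ in $J$.
Define $Z(\alpha_0,W_0,\alpha_1,W_1)$ to hold if $R$ contains a $(J\setminus\{T_0,T_1\})$-refinement that places $T_v$ within $[\alpha_v,W_v]$ for $v=0,1$.
Then $Z\in[\Gamma]$.
By the minimality of $J$, a tuple with $\alpha_0\le W_0<\alpha_1\le W_1$ belongs to $Z$ if and only if $\alpha_0<W_0$ or $\alpha_1<W_1$.

We reduce from the complement of \textsc{Monotone Satisfiability}, where each clause has only positive or only negative literals~\cite{GJ}.
Call a clause a \emph{$v$-clause} if it asks for one of its variables to take the value $v$.
The sentence first chooses existential variables $\alpha_0<\alpha_1$, and then a universal variable $u_i$ for each propositional variable.
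The remaining variables, called \emph{signals}, are existential.

For $v\in\{0,1\}$, let $c_1,\dots,c_m$ be the $v$-clauses, and put $g_{v,0}=\alpha_v$.
For $1\le l\le m$, introduce signals $w_{v,l}\ge\alpha_v$ and $g_{v,l}\ge\alpha_v$ with the constraints
\[M^+(\alpha_v,u_i,w_{v,l})\ \text{ for each variable $i$ of $c_l$},\qquad M^+(g_{v,l-1},w_{v,l},g_{v,l}).\]
Let $W_v=g_{v,m}$, and add the constraint $Z(\alpha_0,W_0,\alpha_1,W_1)$.

If $f$ is a satisfying assignment, then $\forall$ plays $u_i=\alpha_{f(i)}$.
All signals for $v$ are forced to equal $\alpha_v$, so $Z$ fails.
Suppose instead that there is no satisfying assignment.
The player $\exists$ sets $w_{v,l}=\alpha_v$ if $u_i=\alpha_v$ for some variable $i$ of $c_l$.
She sets $g_{v,l}=\alpha_v$ if $g_{v,l-1}=w_{v,l}=\alpha_v$.
All other signals for $v$ get distinct values slightly above $\alpha_v$.
This satisfies the constraints that use $M^+$.
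The values $u_i$ cannot satisfy all clauses, so $W_v>\alpha_v$ for some $v$, and $Z$ holds.
\end{proof}

Theorem~\ref{thm:ll} follows from Lemmas~\ref{lem:head}, \ref{lem:getmplus} and~\ref{lem:mplus}.

\subsection{The Remaining Languages}\label{sec:rest}

A constant endomorphism makes $\CSP(\Gamma)$ trivial.
We show that universal quantifiers restore the hardness.

\begin{theorem}\label{thm:rest}
If neither $\Gamma$ nor its dual is preserved by $\min$, $\mi$, $\mx$ or $\lele$, then $\QCSP(\Gamma)$ is \NP-hard or \coNP-hard.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:BK}, $\CSP(\Gamma\cup\{<\})$ is \NP-hard, and we may assume that $\Gamma$ has a constant endomorphism.
Negative relations are preserved by $\lele$.
By Theorem~\ref{thm:known}, we may therefore assume that $\Gamma$ is neither positive nor an equality language.
We may also assume that
\begin{equation}\label{eq:neg}
\text{every equality relation in $[\Gamma]$ is negative.}
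\end{equation}

Let $O_r$ be the set of images of increasing $r$-tuples under endomorphisms of $\Gamma$.
The increasing tuples form a single orbit of $(\Q;<)$, so $O_r$ has a primitive positive definition in $\Gamma$; see~\cite{Book}.
Any order type in $O_r$ can be obtained from any increasing tuple by an endomorphism.
The relation $O_2$ contains $<$ and $=$, so it is $\le$ or $\Q^2$.

\medskip\noindent
{\bf Case 1: $O_2$ is $\le$.}
Since $\Gamma$ is not positive, there are $R\in\Gamma$ and $t\in R$ such that merging two adjacent values of $t$ gives a tuple outside $R$.
Let $m$ be the number of values of $t$, and let the two values be the $i$-th and the $(i+1)$-st.
Start the sentence with $\exists c_1\forall u_2\exists c_2\dots\forall u_m\exists c_m$ and the constraints $c_{j-1}\le c_j$ and $u_j\le c_j$.
The player $\exists$ can always make $c_1<\dots<c_m$, and $\forall$ can force her to do so.

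Given an instance of $\CSP(\Gamma\cup\{<\})$, quantify its variables existentially at the end of the prefix and confine them to $[c_i,c_{i+1}]$.
Replace each constraint $x<y$ by $x\le y\wedge R(t')$.
Here $t'$ is obtained from $t$ by writing $x$ and $y$ for the $i$-th and $(i+1)$-st values and $c_j$ for the $j$-th value in all other cases.
When the $c_j$ are strictly increasing, this is equivalent to $x<y$.
So the sentence is true exactly when the instance is satisfiable.

\medskip\noindent
{\bf Case 2: $O_2=\Q^2$.}
Every pair is an endomorphic image of every pair of distinct numbers.
Hence, for a primitive positive formula $\psi$,
\begin{equation}\label{eq:two}
\forall a\forall b.\,\psi(a,b)\text{ is true if and only if $\psi(a,b)$ holds for some }a\ne b.
\end{equation}
Say that the pair $ij$ \emph{merges} if $O_3$ contains a non-constant tuple with $x_i=x_j$.
It then contains all such tuples, since an endomorphism can exchange the order of two values.
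If $13$ merges, then so does $12$ or $23$.
Indeed, if $g(0)=g(2)\ne g(1)$, then one of the triples $(0,2,3)$ and $(1,2,3)$ shows this.
Up to duality, four subcases remain.

\smallskip\noindent
\emph{No pair merges.}
Then every endomorphism is constant or injective.
Let $r\ge2$ bound the arities in $\Gamma$, and let $P$ be the set of injective tuples in $O_r$.
The injective endomorphisms preserve $P$, and one of them reverses a pair.
So $<$ has no primitive positive definition from $P$.
Moreover, $P$ is not an equality relation, since $\Gamma$ would otherwise be an equality language.
By Theorem~\ref{thm:BK}, $\CSP(\{P\})$ is \NP-hard.
Replace each constraint $P(\bar x)$ of an instance by
\[\exists w,w'.\;O_{r+2}(w,\bar x,w')\wedge O_3(w,a,w')\wedge O_3(w,b,w').\]
If $a\ne b$, then this formula forces $w\ne w'$, and hence $\bar x\in P$.
Conversely, apply Theorem~\ref{thm:BK} to $\Gamma\cup\{\ne\}$.
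It shows that each $\bar x\in P$ is the image of an increasing tuple under an automorphism $g$ of $\Gamma$.
The images under $g$ of a sufficiently small and a sufficiently large number serve as $w$ and $w'$.
Now~\eqref{eq:two} gives \NP-hardness.

\smallskip\noindent
\emph{The pair $23$ merges, but $12$ does not.}
No endomorphism maps an increasing triple to a triple whose last entry is the unique minimum.
Otherwise, merging the other two entries would show that $12$ merges.
Let $x<y<a<b$, and let $g$ be an endomorphism with $g(a)\ne g(b)$.
We claim that $g(x)<g(y)$.

Since $12$ does not merge, $g$ is injective below $a$.
Suppose that $g(x)>g(y)$, and choose $s$ and $t$ with $x<s<y<t<a$.
The triples $(x,s,y)$ and $(x,y,t)$ give $g(s)<g(y)<g(t)$.
Thus $g$ maps $(x,y,t)$ to a triple whose middle entry is the unique minimum.
Some endomorphism $h$ does the same to the increasing triple $(g(s),g(y),g(x))$.
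Then $h\circ g$ maps $(x,s,y)$ to a triple whose last entry is the unique minimum, a contradiction.

So $O_4(x,y,a,b)$ implies $x<y$ when $a\ne b$, and it holds whenever $x<y<a<b$.
By~\eqref{eq:two}, $\CSP(\Gamma\cup\{<\})$ reduces to $\QCSP(\Gamma)$.

\smallskip\noindent
\emph{The pairs $12$ and $23$ merge, but $13$ does not.}
In every tuple of $O_3$, the middle entry lies weakly between the other two.
Otherwise, those two could be merged while the middle entry is kept apart.
It follows that
\[\exists z.\;O_3(a,x,b)\wedge O_3(a,z,b)\wedge O_3(x,a,z)\wedge O_3(x,b,z)\]
holds if and only if $x=a\vee x=b$.
This contradicts~\eqref{eq:neg}.

\smallskip\noindent
\emph{All three pairs merge.}
Since $\Gamma$ is not an equality language, there is a least $r$ with $O_r\ne\Q^r$, and $r\ge3$.
Every map defined on fewer than $r$ points extends to an endomorphism.
So the non-injective tuples of $O_r$ form an equality relation.
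Let $S$ be the intersection of all relations obtained from $O_r$ by permuting its coordinates.
It contains either all injective tuples or none, so it is an equality relation.
It is symmetric, contains the constant tuples, and differs from $\Q^r$.
By~\eqref{eq:neg}, it consists of the constant tuples.

Hence $O_r$ misses some non-injective tuple, say one with $x_i=x_j$.
As all three pairs merge, $r\ge4$.
By~\eqref{eq:neg}, the contraction of $O_r$ that identifies $x_i$ and $x_j$ is a conjunction of equalities.
So $x_i=x_j$ implies a further equality $x_l=x_m$ in $O_r$.
All projections of $O_r$ to fewer than $r$ coordinates are full.
Therefore $r=4$, the four indices are distinct, and $O_4$ contains the tuples with $x_i=x_j\ne x_l=x_m$.

Take an endomorphism that merges the entries $x_i$ and $x_l$ of an increasing tuple and keeps $x_m$ apart.
It must merge $x_j$ with $x_m$.
Otherwise, a second endomorphism would give $x_i=x_j=x_l\ne x_m$.
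So $O_4$ contains the tuples with $x_i=x_l\ne x_j=x_m$.
By symmetry, it also contains those with $x_j=x_l\ne x_i=x_m$.
Then $S$ contains the tuple $(0,0,1,1)$, a contradiction.
\end{proof}

\subsection{Proof of the Classification}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A language and its dual have the same QCSP.
The three listed classes are tractable by Theorems~\ref{thm:min}, \ref{thm:known} and~\ref{thm:guarded}.
Suppose that neither $\Gamma$ nor its dual belongs to any of them.
Then neither is preserved by $\min$, $\mi$ or $\mx$.

If $\Gamma$ is Ord-Horn, then $\Gamma$ and its dual are preserved by $\lex$.
Neither is preserved by $\pp$, since it would then have type $\cap$.
So $\QCSP(\Gamma)$ is \coNP-hard by Theorem~\ref{thm:known}.
If $\Gamma$ is not Ord-Horn but it or its dual is preserved by $\lele$, then Theorem~\ref{thm:ll} applies.
In all other cases, Theorem~\ref{thm:rest} applies.
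\end{proof}

\section{Generalizations}\label{sec:general}

We now allow non-zero coefficients and an arbitrary quantifier-free matrix.

\begin{proof}[Proof of Theorem~\ref{thm:time}]
Eliminating one quantifier from a DL formula at most doubles its coefficient bound.
So the subformula that follows the $i$-th quantifier is equivalent to a quantifier-free formula with bound $k2^{n-i}$.
Given the values of $x_1,\dots,x_{i-1}$, it suffices to try for $x_i$ the points $x_l+c$, where $l<i$ and $c$ is an integer with $|c|\le k2^{n-i}$, and one point from each open interval into which they divide $\Q$.
The resulting game tree has $(n(k+1)2^n)^{O(n)}$ nodes.
This proves the upper bound.

For the reduction, let $m=\lceil\sqrt N\rceil$.
Arrange the propositional variables in $m$ words of $m$ bits each.
Call $y_0,\dots,y_m$ a \emph{chain} if $y_{j+1}-y_j\in\{0,2^j\}$ for all $j<m$.
A chain is determined by its endpoints, and it displays the binary expansion of $y_m-y_0$.
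Let $F_0(u,v)$ say that $v-u\in\{0,1\}$.
For $j\ge1$, let $F_j(u,v)$ be
\[\exists z.\,(u=z\leftrightarrow z=v)\wedge\forall u',v'.\,\big[(u',v')\in\{(u,z),(z,v),(y_{j-1},y_j)\}\rightarrow F_{j-1}(u',v')\big].\]
By induction, $F_j(u,v)$ holds exactly when $v-u\in\{0,2^j\}$ and $y_{l+1}-y_l\in\{0,2^l\}$ for all $l<j$.
Hence $F_m(y_0,y_0)$ defines the chains.
Its prenex form has $3m$ quantifiers and coefficient bound $1$.

The sentence has the prefix $\exists o,X_1,\dots,X_m\;\forall d_1,\dots,d_s\;\exists y_0,\dots,y_m$, where $s=O(\log N)$.
The truth values of the atoms $d_i>o$ encode the index of a clause.
We require that $y_0=o$, that the $y_j$ form a chain, and that the indexed clause, if there is one, has a literal that is \emph{confirmed}.
A literal on bit $j$ of word $w$ is confirmed if $y_m=X_w$ and, in addition, $y_{j+1}\ne y_j$ for a positive literal or $y_{j+1}=y_j$ for a negative one.

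Given a satisfying assignment, $\exists$ wins by letting $X_w-o$ be the number that word $w$ represents.
Conversely, for each $w$ there is at most one chain from $o$ to $X_w$.
So the literals confirmed by a winning strategy are consistent, and they satisfy every clause.
The sentence has $O(m)$ quantifiers and polynomial length.
\end{proof}

\section{Conclusion and Future Work}\label{sec:conclusion}

We have determined which temporal languages have a tractable quantified problem, assuming $\PP\ne\NP$.
This settles the boundary of tractability for quantified DL with coefficient bound zero.
For non-zero coefficients, we have given an algorithm with a quadratic exponent and a reduction that explains this exponent.

Several questions remain.
Our classification does not identify the exact complexity of the hard cases.
For equality languages they are \NP-complete or \PSPACE-complete~\cite{ZMW}, and it is natural to ask whether this holds for all temporal languages.
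Head-guardedness is defined in terms of all relations in $[\Gamma]$, and a syntactic description would be useful.
Finally, we have not classified the languages with non-zero coefficients.
Lemma~\ref{lem:criterion} does not extend to them directly.
A variable can then meet a given point at several different offsets, so the game at that point is no longer Boolean.

\end{document}
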